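# Absolute continuity of arithmetic Furstenberg measures: the Bell–Ho–Strichartz conjecture and barycentric subdivision

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Bell, Ho and Strichartz that the limiting angular distribution of energy on the Sierpiński gasket is absolutely continuous. Its density lies in $L^2$, is positive almost everywhere, and is discontinuous almost everywhere. We also answer a question of Diaconis and Miclo: the limiting shape distribution of random barycentric subdivision has an $L^2$ density. Both results come from explicit criteria for absolute continuity of Furstenberg measures of rational matrices, proved with Hecke operators.

## 1. Introduction

### 1.1 Energy on the Sierpiński gasket

Let $\lambda_h$ be the energy measure of a harmonic function $h$ on the standard Sierpiński gasket, and let $\lambda$ be the Kusuoka measure. For $w\in\{1,2,3\}^n$, let $K_w$ be the corresponding cell. Bell, Ho and Strichartz [BHS] showed that the mean of the energy density over a cell is a weighted mean of its corner values:
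$$
\frac{\lambda_h(K_w)}{\lambda(K_w)}=\sum_{j=1}^3 b_j^{(w)}\lim_{k\to\infty}\frac{\lambda_h(K_{wj^k})}{\lambda(K_{wj^k})}.
$$
The weights $b_j=b_j^{(w)}$ sum to $1$ and do not depend on $h$. They lie in a disc centred at $(\frac13,\frac13,\frac13)$, with polar angle
$$
\Theta(w)=\arg\Big(\frac{b_1-b_2}{\sqrt2}+i\,\frac{2b_3-b_1-b_2}{\sqrt6}\Big).
$$

Choose $w$ uniformly and let $n\to\infty$. Bell, Ho and Strichartz conjectured that the weights concentrate on the boundary of the disc, and that the law of $\Theta(w)$ converges to an absolutely continuous measure ([BHS, Conjectures 7.1 and 7.2], as formulated in [Hi]). Hino [Hi] proved the first assertion and wrote that there were "no clues" concerning the second. I know of no later progress on it.

**Theorem 1.** *The law of $\Theta(w)$ converges weakly to an absolutely continuous measure. Its density belongs to $L^2$ and is positive almost everywhere. Every version of the density is discontinuous at almost every point.*

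### 1.2 Barycentric subdivision

Cut a triangle along its medians, choose one of the six pieces uniformly, and repeat. The triangles become flat. The shape of a flat triangle is the ratio of its shortest side to its longest side, and subdivision of flat triangles defines a Markov chain on $[0,\frac12]$. Diaconis and Miclo [DM] proved that this chain has a unique attracting invariant measure, which has no atoms and has full support. They left open whether it is absolutely continuous.

**Theorem 2.** *This invariant measure is absolutely continuous, with density in $L^2[0,\frac12]$.*

### 1.3 General criteria

Let $G=\mathrm{PSL}_2(\mathbb R)$ act on the projective line $\mathbb P=\mathbb R/\pi\mathbb Z$, which carries normalized Lebesgue measure $m$. Fix a lattice $L\subset\mathbb R^2$ with stabilizer $\Gamma\subset G$, a conjugate of $\mathrm{PSL}_2(\mathbb Z)$.

Let $G_L$ be the group of elements $g=\pm M/\sqrt{\det M}$, where $ML\subset L$ and $\det M>0$. Choose $M$ primitive, meaning that $ML\not\subset kL$ for all integers $k\ge2$, and put $D(g)=\det M$. Then $D$ is constant on cosets $\Gamma g$, $D(g^{-1})=D(g)$, and $D(gg')$ divides $D(g)D(g')$. Norms of elements of $G$ always refer to representatives of determinant one.

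Let $\mu$ be a finitely supported probability measure on $G_L$. Assume that it is *non-elementary*: its support lies in no compact subgroup and preserves no nonempty finite subset of $\mathbb P$. Let $Z_n=X_n\cdots X_1$, where the $X_i$ are independent with law $\mu$, and let $\mu^n$ be the law of $Z_n$. There is a unique $\mu$-stationary probability measure $\nu$ on $\mathbb P$, the *Furstenberg measure*.

By the subadditive ergodic theorem, the limits
$$
\chi=\lim\tfrac1n\log\|Z_n\|,\qquad h=-\lim\tfrac1n\log\mu^n(Z_n),\qquad \Delta=\lim\tfrac1n\log D(Z_n)
$$
exist and are constant almost surely. Put
$$
\kappa=\limsup\tfrac1n\log\max_g\#(\Gamma g\cap\operatorname{supp}\mu^n),\qquad \theta=\tfrac7{64}.
$$

**Theorem 3.** *If*
$$
h>\chi+\tfrac12\min(\kappa,2\chi)+(\tfrac12+\theta)\Delta,
$$
*then $\nu$ has a density in $L^p$ for some $p>1$. In particular, $h>2\chi+\frac{39}{64}\Delta$ suffices.*

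**Theorem 4.** *Suppose that there are positive constants $C,a,\beta,\Lambda$ such that, for all $n\geq1$, $g\in G_L$ and unit vectors $u$,*

1. $\mu^n(\Gamma g)\le Ca^nD(g)^{-5/8}$,
2. $\mathbb E|Z_nu|^4\le C\beta^n$,
3. $\mathbb E|X_1^{-1}u|^{-2}\le\Lambda$.

*If $a^4\beta\Lambda<1$, then $\nu$ has a density in $L^2$.*

**Earlier general results.** Hochman and Solomyak [HS] proved that $\dim\nu=\min(1,h/2\chi)$ in this setting. This does not decide absolute continuity when the dimension is one. Finitely supported measures with absolutely continuous $\nu$ were first obtained, non-explicitly, by Bárány, Pollicott and Simon [BPS]. Bourgain's construction [Bo] and its extensions [BISG, Le] use measures supported sufficiently near the identity. Kittle [Ki] gave a criterion that requires $h/\chi$ to exceed a sufficiently large constant.

Theorems 3 and 4 are restricted to rational matrices and do not contain those results. Their advantage is that the constants are small enough to treat prescribed systems. For a natural class, we obtain absolute continuity whenever $h/2\chi>32/25$, while $h/2\chi\ge1$ is necessary (Corollary 7).

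### 1.4 Method

Our treatment of the gasket resembles the scheme of Hino, Inui and Nitta [HIN], which builds on Kusuoka's matrix description of energy measures. They express energy ratios through a projective action, replace long matrix products by rank-one approximations, and detect irregularity at periodic points. Section 5 has similar steps.

They work on an edge of the gasket, where two matrices contract a common cone. We need all three matrices, so we obtain contraction from Furstenberg's theorem, which was already used in [Hi].

Contraction identifies the limit measure. To prove absolute continuity, we lift densities to $G$ and dominate the random walk by a Hecke operator. Deducing regularity from a spectral gap at small scales is an idea of Bourgain [Bo]. Obtaining explicit gaps from Hecke operators goes back to Lubotzky, Phillips and Sarnak [LPS].

## 2. The Hecke estimate

We use two standard results.

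**Furstenberg's theorem** [BL, Part A, Chapters II–III]. *For finitely supported non-elementary $\mu$, the stationary measure $\nu$ is unique, $\chi>0$, and $Z_nu$ converges in law to $\nu$ for every $u\in\mathbb P$.*

Let $X=\Gamma\backslash G$, with its finite invariant measure. Let $\mathcal M_N\subset G$ be the set of elements $\pm M/\sqrt N$ with $ML\subset L$ and $\det M=N$. Define
$$
T_N\psi(\Gamma x)=\sum_{g\in\Gamma\backslash\mathcal M_N}\psi(\Gamma gx).
$$
Write $\tau(N)$ and $\sigma(N)$ for the number and the sum of the divisors of $N$.

**The Hecke bound.** *We have $T_N1=\sigma(N)$. For $\psi\in L^2(X)$ of mean zero,*
$$
\|T_N\psi\|_2\le\tau(N)N^{1/2+\theta}\|\psi\|_2.\tag{1}
$$

This follows from the spectral decomposition of $L^2(X)$ and the bounds of Deligne and Kim–Sarnak [KS]. See [COU, GM] for the passage to operator norms. The Ramanujan–Petersson conjecture would allow $\theta=0$.

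For a finitely supported positive measure $\alpha$ on $G$, let $P_\alpha f$ be the density of $\sum_g\alpha(g)\,g_*(fm)$. Representing points of $\mathbb P$ by unit vectors, we have
$$
P_\alpha f(u)=\sum_g\alpha(g)\,|g^{-1}u|^{-2}f(g^{-1}u).
$$
Put $P=P_\mu$. Furstenberg's theorem gives $(P^n1)m\to\nu$ weakly.

**Proposition 5.** *Let $\alpha$ be supported on $\{g\in G_L:D(g)=N,\ \|g\|\le R\}$, and put*
$$
A=\max_g\Big(\sum_{\gamma\in\Gamma}\alpha(\gamma g)^2\Big)^{1/2}.
$$
*For every probability density $f\in L^2(m)$,*
$$
\|P_\alpha f\|_2\le CAR\,\big(\tau(N)N^{1/2+\theta}\|f\|_2+\sigma(N)\big),
$$
*where $C$ depends only on $L$.*

*Proof.* **Step 1: lift to $G$.** Fix $u_0\in\mathbb P$ with stabilizer $G_0$, and put $\pi(x)=xu_0$. In the decomposition $x=kb$, with $k\in\mathrm{PSO}(2)$ and $b\in G_0$, Haar measure is $dx=dk\,d_rb$. Here $dk$ has mass one and $d_rb$ is right Haar measure. Fix $\phi\in C_c(G_0)$ with $\phi\geq0$ and $\int\phi\,d_rb=1$, and set
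$$
F(kb)=f(ku_0)\phi(b).
$$
Then $\pi_*(F\,dx)=fm$ and $\|F\|_2\le C\|f\|_2$. Moreover, $F$ is supported in a compact set $\Omega$ independent of $f$.

The sum $\bar F(\Gamma x)=\sum_{\gamma\in\Gamma}F(\gamma x)$ has at most $\#(\Gamma\cap\Omega\Omega^{-1})$ nonzero terms. Hence $\|\bar F\|_2\le C\|f\|_2$, while $\int_X\bar F=1$. Subtracting the mean and applying (1) gives
$$
\|T_N\bar F\|_2\le C\big(\tau(N)N^{1/2+\theta}\|f\|_2+\sigma(N)\big).\tag{2}
$$

**Step 2: dominate by $T_N$.** Put $H(x)=\sum_g\alpha(g)F(g^{-1}x)$. Let $\Gamma g_1,\dots,\Gamma g_r$ be the distinct cosets meeting the support of $\alpha$. For $\gamma\in\Gamma$,
$$
H(\gamma x)=\sum_{i=1}^r\sum_{\eta\in\Gamma}\alpha(\eta g_i)\,F(g_i^{-1}\eta^{-1}\gamma x).
$$
Each inner sum is a convolution on $\Gamma$. The triangle inequality and Young's inequality for $\ell^2*\ell^1$ give
$$
\Big(\sum_\gamma H(\gamma x)^2\Big)^{1/2}
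\le A\sum_{i,\eta}F(g_i^{-1}\eta x)
\le A\sum_{g\in\mathcal M_N}F(gx)
=A\,T_N\bar F(\Gamma x).
$$
The second inequality holds because $F\ge0$ and the $g_i^{-1}\eta$ are distinct elements of $\mathcal M_N$. Squaring and integrating over $X$ yields
$$
\|H\|_{L^2(G)}\le A\|T_N\bar F\|_{L^2(X)}.\tag{3}
$$

**Step 3: project to $\mathbb P$.** By equivariance, $\pi_*(H\,dx)=(P_\alpha f)m$. The function $H$ is supported in $\mathcal B=\{x:\|x\|\le CR\}$. This set lies over a hyperbolic disc of radius $2\log(CR)$, so $\operatorname{vol}\mathcal B=O(R^2)$. It is invariant under left rotations, so $\pi_*(1_{\mathcal B}\,dx)=(\operatorname{vol}\mathcal B)\,m$. For $\psi\in L^2(m)$, Cauchy–Schwarz therefore gives
$$
\Big|\int\psi\,P_\alpha f\,dm\Big|=\Big|\int_{\mathcal B}(\psi\circ\pi)H\,dx\Big|\le CR\|\psi\|_2\|H\|_2.
$$
Thus $\|P_\alpha f\|_2\le CR\|H\|_2$. Combine this with (2) and (3). ∎

## 3. Proofs of the criteria

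Let $D_0$ be the product of the values of $D$ on $\operatorname{supp}\mu$. On $\operatorname{supp}\mu^n$, every value of $D$ divides $D_0^n$. There are therefore at most $(n+1)^C$ such values. We apply Proposition 5 to each value separately, using $\tau(N)=O_\varepsilon(N^\varepsilon)$. Below, $f$ is a probability density in $L^2$, and the constants $C_n$ do not depend on $f$.

### Proof of Theorem 4

Choose $R$ with $(\beta\Lambda)^{1/4}<R<1/a$. Write $\mu^n=\alpha+\alpha'$, where $\alpha$ is the restriction to $\{\|g\|\le R^n\}$.

On the part of $\alpha$ where $D=N$, condition 1 gives $A\le Ca^nN^{-5/8}$. Since $\frac12+\theta<\frac58$, Proposition 5 gives
$$
\|P_\alpha f\|_2\le C(n+1)^C(aR)^n\|f\|_2+C_n.
$$

By condition 2 and Markov's inequality, $\alpha'$ has mass at most $C(\beta/R^4)^n$. Condition 3 says that $P1\le\Lambda$, so $P_{\alpha'}1\le P^n1\le\Lambda^n$. Cauchy–Schwarz gives $(P_{\alpha'}f)^2\le(P_{\alpha'}1)\,P_{\alpha'}(f^2)$. Integrating,
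$$
\|P_{\alpha'}f\|_2^2\le C(\beta\Lambda/R^4)^n\|f\|_2^2.
$$

We can therefore fix $n$ such that
$$
\|P^nf\|_2\le\tfrac12\|f\|_2+C_n
$$
for all $f$. By iteration, the densities $P^{nk}1$ are bounded in $L^2$. Their weak limit $\nu$ thus has an $L^2$ density. ∎

### Proof of Theorem 3

First, any coset $\Gamma g$ contains $O(R^2)$ elements of norm at most $R$, uniformly in $g$. Indeed, take a compact neighbourhood $U$ of the identity with $U^{-1}U\cap\Gamma=\{1\}$. The sets $U\gamma g$ are disjoint and have the same volume as $U$. Those with $\|\gamma g\|\le R$ lie in a set of volume $O(R^2)$.

For $\varepsilon>0$, let $E_n$ be the set of $g\in\operatorname{supp}\mu^n$ satisfying
$$
\mu^n(g)\le e^{-(h-\varepsilon)n},\qquad\|g\|\le e^{(\chi+\varepsilon)n},\qquad D(g)\le e^{(\Delta+\varepsilon)n}.
$$
Then $\delta_n=1-\mu^n(E_n)\to0$. Put $\kappa'=\min(\kappa,2\chi)$. Each coset contains at most $Ce^{(\kappa'+2\varepsilon)n}$ elements of $E_n$. For the restriction of $\mu^n$ to $E_n$, we thus have
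$$
A\le Ce^{(\kappa'/2-h+2\varepsilon)n}.
$$

Write $P^n=(1-\delta_n)Q_0+\delta_nQ_1$, where $Q_0$ and $Q_1$ correspond to $\mu^n$ conditioned on $E_n$ and on its complement. If $\delta_n=0$, let $Q_1$ be the identity. Take $\varepsilon$ small. Proposition 5 and the hypothesis give $c>0$ such that, for large $n$,
$$
\|Q_0f\|_2\le e^{-cn}\|f\|_2+C_n.
$$
The action of a single $g$ on densities has $L^2$ operator norm at most $\|g\|$. Hence $\|Q_1f\|_2\le e^{c'n}\|f\|_2$, with $c'$ independent of $n$.

Fix $n$ so large that $\delta_nc'<(1-\delta_n)c$. For sufficiently small $t\in(0,1)$,
$$
\rho:=(1-\delta_n)e^{-cnt}+\delta_ne^{c'nt}<1.
$$
Let $i_1,i_2,\dots\in\{0,1\}$ be independent, each equal to $1$ with probability $\delta_n$. Put $f_0=1$ and $f_k=Q_{i_k}f_{k-1}$. These are probability densities with $\mathbb Ef_k=P^{nk}1$, and
$$
\mathbb E\|f_k\|_2^t\le\rho\,\mathbb E\|f_{k-1}\|_2^t+C_n^t.
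$$
So $\sup_k\mathbb E\|f_k\|_2^t<\infty$. For an open set $E\subset\mathbb P$,
$$
\int_EP^{nk}1\,dm\le\mathbb E\min\big(1,\|f_k\|_2\,m(E)^{1/2}\big)\le Cm(E)^{t/2}.
$$
It follows that $\nu(E)\le Cm(E)^{t/2}$ for open sets, and hence for Borel sets. Thus $\nu$ has a density $f$. Taking $E=\{f>y\}$ gives $m(f>y)\le Cy^{-1/(1-t/2)}$. Therefore $f\in L^p$ for $p<1/(1-t/2)$. ∎

## 4. Checking the hypotheses

For a word $w=w_1\cdots w_n$, write $M_w=M_{w_n}\cdots M_{w_1}$, and let $g_w$ be its class in $G$.

**Lemma 6.** *Let $p$ be prime, and let $M_1,\dots,M_k$ be endomorphisms of $L$ of determinant $p$. Suppose that their reductions are projections of $L/pL$ onto one common line, with pairwise distinct kernels. Then, for words of length $n$, we have $D(g_w)=p^n$, and the cosets $\Gamma g_w$ are distinct.*

*Proof.* Modulo $p$ we have $M_iM_j\equiv M_j$, so $M_w\equiv M_{w_1}\not\equiv0$. Thus $M_w$ is primitive. If $\Gamma g_w=\Gamma g_{w'}$, then $M_w=\gamma M_{w'}$ for some $\gamma\in\mathrm{SL}(L)$. Comparing kernels modulo $p$ gives $w_1=w_1'$. Cancel this factor and use induction. ∎

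**Corollary 7.** *In Lemma 6, suppose that $k=p$ and that the uniform measure on $g_1,\dots,g_p$ is non-elementary. Then $\nu$ is absolutely continuous if $2\chi<\frac{25}{32}\log p$, and singular if $2\chi>\log p$. Under the Ramanujan–Petersson conjecture, it is absolutely continuous whenever $2\chi<\log p$.*

*Proof.* Here $h=\Delta=\log p$ and $\kappa=0$. Apply Theorem 3, whose proof works for any $\theta\ge0$ satisfying (1). Singularity follows from the dimension formula of [HS]. ∎

**Lemma 8.** *Suppose that $\mu$ is invariant under conjugation by the rotation through $2\pi/3$, and that $\operatorname{tr}(g^{\mathsf T}g)=2c$ on its support. Put $r=\sqrt{(c-1)/(c+1)}$. Then conditions 2 and 3 hold with*
$$
\beta=\frac{3c^2-1}2,\qquad\Lambda=\frac{1+r^3}{1-r^3}.
$$

*Proof.* Identify $\mathbb R^2$ with $\mathbb C$. For a suitable phase $\varphi_g$,
$$
|ge^{i\varphi}|^2=c-\sqrt{c^2-1}\cos(2\varphi-\varphi_g).
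$$
The reciprocal is the Poisson kernel $1+2\sum_{k\ge1}r^k\cos k(2\varphi-\varphi_g)$. Averaging over the three conjugates of $g$ removes all harmonics with $3\nmid k$. Thus $\mathbb E|X_1u|^4=\beta|u|^4$, which iterates to give condition 2. The same averaging applied to $g^{-1}$ gives $\mathbb E|X_1^{-1}u|^{-2}\le1+2\sum_{k\ge1}r^{3k}=\Lambda$ for unit $u$. ∎

## 5. Proof of Theorem 1

### 5.1 The projective system

Let $A_j$ be the harmonic extension matrices, and put $A_w=A_{w_n}\cdots A_{w_1}$ and $d_j=(1,1,1)^{\mathsf T}-3e_j$. By [Hi, Section 2],
$$
b_j^{(w)}=\frac{|A_w^{\mathsf T}d_j|^2}{\sum_i|A_w^{\mathsf T}d_i|^2}.\tag{4}
$$
On the plane of vectors with coordinate sum zero, $A_j^{\mathsf T}$ has eigenvalue $3/5$ along $d_j$ and eigenvalue $1/5$ along its orthogonal complement [HIN, Lemma 3.1].

Identify this plane with $\mathbb C$ by the similarity $d_j\mapsto\omega^j$, where $\omega=e^{2\pi i/3}$. Then $5A_j^{\mathsf T}$ becomes the symmetric map
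$$
M_jz=2z+\omega^{2j}\bar z.
$$
It has eigenvalue $3$ along $\omega^j$ and eigenvalue $1$ along $i\omega^j$. Let $\mu$ be uniform on the elements $g_j=M_j/\sqrt3$. They are hyperbolic with disjoint pairs of fixed points, so $\mu$ is non-elementary.

Let $s_1\ge s_2$ be the singular values of $M_w$, and let $\varphi_w\in\mathbb P$ be the top eigendirection of $M_wM_w^{\mathsf T}$. Formula (4) becomes
$$
b_j^{(w)}=\frac13\Big(1+\frac{s_1^2-s_2^2}{s_1^2+s_2^2}\cos\big(2\varphi_w-\tfrac{4\pi j}3\big)\Big).
$$
Substitution gives $\Theta(w)=2\varphi_w+\pi/2$ whenever $s_1>s_2$.

Since $\chi>0$, the ratio $s_2/s_1=\|g_w\|^{-2}$ tends to zero in probability. Thus $M_w/s_1$ is asymptotically of rank one. If $u$ makes angle $\psi$ with the top right singular direction of $M_w$, then the angle between $g_wu$ and $\varphi_w$ has tangent $(s_2/s_1)|\tan\psi|$. Take $u$ uniform and independent of $w$. This angle then tends to zero in probability, so $\varphi_w$ converges in law to $\nu$.

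It remains to prove the stated properties for $\nu$.

### 5.2 The $L^2$ density

Each $M_j$ has determinant $3$ and maps $L=\mathbb Z[\omega]$ into itself. Modulo $3L$, it kills $\omega^j$ and fixes the nonzero vector $\sqrt{-3}\,\omega^j\equiv\sqrt{-3}$. The vectors $1,\omega,\omega^2$ span distinct lines modulo $3L$. Lemma 6 therefore gives condition 1 with $a=3^{-3/8}$.

Lemma 8 applies with $c=5/3$ and $r=1/2$, giving $\beta=11/3$ and $\Lambda=9/7$. Hence
$$
a^4\beta\Lambda=\frac{11}{7\sqrt3}<1.
$$
By Theorem 4, $\nu=fm$ with $f\in L^2$. This proves the conjecture.

### 5.3 Positivity

Let $\varphi_j$ be the attracting fixed point of $g_j$. These three points are $0,\pi/3,2\pi/3$ in some order. In the coordinate $\tan(\varphi-\varphi_j)$, the map $g_j^{-1}$ is multiplication by $3$. Its angular derivative is
$$
\frac3{5-4\cos2(\varphi-\varphi_j)}.
$$
This exceeds $1$ when $|\varphi-\varphi_j|<\pi/6$. The points $\varphi_j\pm\pi/6$ have derivative $1$ and are mapped to the other two attracting points.

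We first show that $\nu$ has full support. The support is closed, infinite and forward invariant, so it contains every $\varphi_j$. Suppose that $J$ is a longest complementary open arc. By stationarity, each $g_j^{-1}J$ is $\nu$-null. If $J$ contains a point $\varphi_j\pm\pi/6$, then $g_j^{-1}J$ contains an attracting point, which is impossible. Otherwise $J$ lies within $\pi/6$ of some $\varphi_j$. Then $g_j^{-1}J$ is a longer null arc, which is also impossible.

Stationarity gives, almost everywhere,
$$
f(u)\ge3^{-|w|}\,|g_w^{-1}u|^{-2}f(g_w^{-1}u).\tag{5}
$$
So each $g_j^{-1}$ maps $E=\{f=0\}$ into itself, up to null sets.

At every point, one of the maps $g_j^{-1}$ or $g_i^{-1}g_j^{-1}$ has derivative greater than $1$. By compactness, there are $\delta>0$ and $\rho>1$ such that, on each arc of length at most $\delta$, one of these maps has derivative at least $\rho$ throughout.

Suppose that $m(E)>0$. Given $\varepsilon>0$, choose an arc of length at most $\delta$ in which $E^c$ has relative measure at most $\varepsilon$. Expand it by these maps until its length exceeds $\delta$. The preceding lengths sum to at most $\delta/(1-\rho^{-1})$, and the logarithms of the derivatives are Lipschitz. The composition therefore has distortion bounded independently of $\varepsilon$.

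We obtain arcs $J_\varepsilon$ of length at least $\delta$ with $m(J_\varepsilon\setminus E)\le C\varepsilon$. Hence $\nu(J_\varepsilon)\to0$, which contradicts full support. Thus $f>0$ almost everywhere.

### 5.4 Discontinuity

Let $J$ be a nonempty open arc. Since $\nu(J)>0$, Furstenberg's theorem shows that the arcs $g_w^{-1}J$ cover $\mathbb P$. Rotation through $\pi/2$ conjugates every $g_j$ to its inverse. It follows that the arcs $g_wJ$ also cover $\mathbb P$.

Suppose that a version of $f$ is continuous at a point where it is finite and positive. Then $f$ is bounded above and away from zero on some open arc $J$. By (5), it is essentially bounded away from zero on each $g_wJ$, and essentially bounded above on each $g_w^{-1}J$. Compactness gives $0<c\le f\le C$ almost everywhere on $\mathbb P$.

Now examine the fixed point $0$ of $g_3$. Put $I_k=\{|\tan\varphi|\le3^{-k}\}$ and $q_k=3^k\nu(I_k)$. The upper bound on $f$ makes $(q_k)$ bounded. However, $g_3^{-1}I_{k+1}=I_k$, so stationarity and the lower bound give
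$$
q_{k+1}=q_k+3^k\big(\nu(g_1^{-1}I_{k+1})+\nu(g_2^{-1}I_{k+1})\big)\ge q_k+c'
$$
with $c'>0$ independent of $k$. This is a contradiction. Since $0<f<\infty$ almost everywhere, Theorem 1 follows. ∎

## 6. Proof of Theorem 2

### 6.1 The projective system

Fix an equilateral triangle $\triangle_0$ of side $1$. Let $L$ be its *edge lattice*, the lattice generated by its edge vectors. There are $18$ orientation-preserving affine maps from $\triangle_0$ onto its six pieces. Choose $S_1,S_2,\dots$ independently and uniformly among them, with linear parts $B_1,B_2,\dots$. Then
$$
\triangle_n=S_1\cdots S_n\triangle_0
$$
is the subdivision chain, with edge lattices $L_n=B_1\cdots B_nL$. Each $L_{n+1}$ contains $L_n$ with index $6$. Let $X_i\in G_L$ be the class of $B_i^{-1}$, and let $\mu$ be its law.

The measure $\mu$ is invariant under left and right multiplication by the rotation through $2\pi/3$. The group generated by its support contains this rotation and an element outside $\mathrm{PSO}(2)$, so it lies in no compact subgroup. A nonempty finite invariant subset of $\mathbb P$ would have at least three points, which would force the group to be finite. Thus $\mu$ is non-elementary.

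Let $\ell$ be a nonzero linear functional with kernel $u\in\mathbb P$, and let $\xi(u)\in[0,\frac12]$ be the shape of the flat triangle $\ell(\triangle_0)$. The functional $\ell B_1\cdots B_n$ has kernel $Z_nu$, so $\ell(\triangle_n)$ has shape $\xi(Z_nu)$. The Diaconis–Miclo measure is therefore $\xi_*\nu$.

On each of six closed arcs covering $\mathbb P$, the function $\xi$ is a ratio of independent linear forms and is a diffeomorphism onto $[0,\frac12]$. So it suffices to show that $\nu$ has an $L^2$ density.

The squared side lengths of a piece of $\triangle_0$ sum to $\frac14+\frac1{12}+\frac13=\frac23$. This sum also equals $\frac32\operatorname{tr}(B_i^{\mathsf T}B_i)$. Since $\det B_i=\frac16$, Lemma 8 applies with $c=4/3$ and $r=1/\sqrt7$. It gives
$$
\beta=\tfrac{13}6,\qquad\Lambda<\tfrac98.\tag{6}
$$

### 6.2 Coset probabilities

Recall the Bruhat–Tits tree at a prime $l$ [Se, Chapter II]. Its vertices are homothety classes of $\mathbb Z_l$-lattices. Two classes are at distance $k$ when they have nested representatives with cyclic quotient of order $l^k$.

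Let $y_i$ and $v_i$ be the classes of $L_i\otimes\mathbb Z_2$ and $L_i\otimes\mathbb Z_3$. For fixed $n$, the coset $\Gamma Z_n$ determines $L_n$, and hence $y_n$ and $v_n$. By the elementary divisor theorem,
$$
D(Z_n)=2^{\operatorname{dist}(y_0,y_n)}\,3^{\operatorname{dist}(v_0,v_n)}.\tag{7}
$$

Choosing a piece of $\triangle_i$ amounts to choosing a uniform ordering $(p,q,r)$ of its vertices. The piece has vertices $p$, $(p+q)/2$ and $(p+q+r)/3$. Put $e=q-p$ and $e'=r-p$, so that
$$
L_{i+1}=\mathbb Z\,\frac e2+\mathbb Z\,\frac{e+e'}3.
$$

*At the prime $2$*, we adjoin $e/2$ to $L_i$. The three choices of $r$ give the three distinct neighbours of $y_i$.

*At the prime $3$*, consider the doubled medians
$$
m_p=e+e',\qquad m_q=e'-2e,\qquad m_r=e-2e'.
$$
They are primitive in $L_i$ and congruent modulo $3L_i$. The lattice $L_{i+1}\otimes\mathbb Z_3$ is obtained by adjoining one third of any of them. So $v_{i+1}$ is already determined by $\triangle_i$.

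The doubled median of the chosen piece at $p$ is
$$
\frac e2+\frac{e+e'}3=\frac{m_q}3+\frac{3e}2.
$$
Applying the preceding observation to that piece gives
$$
L_{i+2}\otimes\mathbb Z_3=(L_i\otimes\mathbb Z_3)+\mathbb Z_3\,\frac{m_q}9.
$$
The quotient by $L_i\otimes\mathbb Z_3$ is cyclic of order $9$, so the path $(v_i)$ never backtracks. Any two doubled medians have determinant $\pm3$ in the basis $e,e'$. They therefore generate distinct subgroups modulo $9L_i$. Hence the three choices of $q$ give distinct values of $v_{i+2}$.

Fix a possible value $(y^*,v^*)$ of $(y_n,v_n)$. Let $v_0^*,\dots,v_n^*$ be the geodesic from $v_0$ to $v^*$. Put $t=2^{5/8}$ and, for $0\le i\le n-1$, define
$$
Y_i=\mathbf 1\{v_j=v_j^*\text{ for all }j\le i+1\}\;t^{-\operatorname{dist}(y_i,y^*)}.
$$
This is determined by $S_1,\dots,S_i$.

For $i\le n-2$, at most one choice of $q$ allows $Y_{i+1}\ne0$. Given $q$, the two choices of $r$ lead to distinct neighbours of $y_i$. At most one of these is closer to $y^*$. Therefore
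$$
\mathbb E[Y_{i+1}\mid S_1,\dots,S_i]\le\frac{t+t^{-1}}6\,Y_i.
$$
On the event $(y_n,v_n)=(y^*,v^*)$ we have $Y_{n-1}=t^{-1}$. The probability of this event is thus at most
$$
t\Big(\frac{t+t^{-1}}6\Big)^{n-1}t^{-\operatorname{dist}(y_0,y^*)}.
$$
Now $t+t^{-1}<2.2$ and $\operatorname{dist}(v_0,v^*)=n$. By (7), condition 1 holds with $a=1.1\cdot3^{-3/8}$. Together with (6), this gives
$$
a^4\beta\Lambda<0.29\cdot\tfrac{13}6\cdot\tfrac98<1.
$$
Theorem 4 completes the proof. ∎

## 7. An example with two matrices

Theorem 4 also applies to the Anderson–Bernoulli transfer matrices at energy $0$ with potential $\pm1/\sqrt2$.

**Proposition 9.** *The uniform measure on*
$$
g_\pm=\begin{pmatrix}\pm1/\sqrt2&-1\\1&0\end{pmatrix}
$$
*has a Furstenberg measure with an $L^2$ density.*

*Proof.* The elements $g_+g_-^{-1}$ and $g_-^{-1}g_+$ are parabolic with distinct fixed points, so the measure is non-elementary.

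Let $L$ have basis $(4,0),(2,\sqrt2)$. In this basis, $\sqrt2g_+$ and $\sqrt2g_-$ are
$$
\begin{pmatrix}-1&-1\\4&2\end{pmatrix},\qquad\begin{pmatrix}-3&-2\\4&2\end{pmatrix}.
$$
Lemma 6 applies with $p=2$ and gives $a=2^{-3/8}$.

In the original coordinates, put $V(x,y)=4x^4+11x^2y^2+2y^4$. Then
$$
\mathbb EV(g_\pm(x,y))=\tfrac{17}2x^4+23x^2y^2+4y^4\le\tfrac{17}8V(x,y),
$$
so we may take $\beta=17/8$. For a unit vector $u=(x,y)$ and $t=y^2$,
$$
\mathbb E|g_\pm^{-1}u|^{-2}=\frac{1+t/2}{1-t+9t^2/4}\le\frac97,
$$
because $81t^2-50t+8>0$. Finally, $a^4\beta\Lambda=153/(112\sqrt2)<1$. ∎

Two questions on the gasket are not settled here. One is whether the density in Theorem 1 is essentially bounded. The other, raised in [Hi], is whether the limiting angular law is singular when cells are sampled by Kusuoka measure instead of uniformly.

## References

- [BHS] R. Bell, C.-W. Ho, R. S. Strichartz, *Energy measures of harmonic functions on the Sierpiński gasket*, Indiana Univ. Math. J. 63 (2014), 831–868.
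- [BISG] R. Boutonnet, A. Ioana, A. Salehi Golsefidy, *Local spectral gap in simple Lie groups and applications*, Invent. Math. 208 (2017).
- [BL] P. Bougerol, J. Lacroix, *Products of Random Matrices with Applications to Schrödinger Operators*, Birkhäuser, 1985.
- [Bo] J. Bourgain, *Finitely supported measures on $SL_2(\mathbb R)$ which are absolutely continuous at infinity*, Lecture Notes in Math. 2050, Springer, 2012.
- [BPS] B. Bárány, M. Pollicott, K. Simon, *Stationary measures for projective transformations: the Blackwell and Furstenberg measures*, J. Stat. Phys. 148 (2012).
- [COU] L. Clozel, H. Oh, E. Ullmo, *Hecke operators and equidistribution of Hecke points*, Invent. Math. 144 (2001).
- [DM] P. Diaconis, L. Miclo, *On barycentric subdivision*, Combin. Probab. Comput. 20 (2011); extended version arXiv:1007.3385.
- [GM] D. Goldstein, A. Mayer, *On the equidistribution of Hecke points*, Forum Math. 15 (2003).
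- [Hi] M. Hino, *Some properties of energy measures on Sierpinski gasket type fractals*, J. Fractal Geom. 3 (2016); arXiv:1510.00475.
- [HIN] M. Hino, K. Inui, K. Nitta, *Pointwise regularity and irregularity of energy densities on $N$-dimensional Sierpinski gaskets*, arXiv:2602.06642.
- [HS] M. Hochman, B. Solomyak, *On the dimension of Furstenberg measure for $SL_2(\mathbb R)$ random matrix products*, Invent. Math. 210 (2017).
- [Ki] S. Kittle, *Absolutely continuous Furstenberg measures*, arXiv:2305.05757.
- [KS] H. Kim, P. Sarnak, *Refined estimates towards the Ramanujan and Selberg conjectures*, Appendix 2 to H. Kim, J. Amer. Math. Soc. 16 (2003), 139–183.
- [Le] F. Lequen, *Absolutely continuous Furstenberg measures for finitely-supported random walks*, arXiv:2205.11138.
- [LPS] A. Lubotzky, R. Phillips, P. Sarnak, *Hecke operators and distributing points on the sphere I*, Comm. Pure Appl. Math. 39 (1986).
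- [Se] J.-P. Serre, *Trees*, Springer, 1980.
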